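\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Cantor}{2^{\mathbb N}}
\newcommand{\leT}{\leq_{\mathrm T}}
\newcommand{\geT}{\geq_{\mathrm T}}
\newcommand{\ltT}{<_{\mathrm T}}
\newcommand{\eqT}{\equiv_{\mathrm T}}
\newcommand{\join}{\mathbin{\oplus}}
\newcommand{\concat}{\mathbin{{}^{\smallfrown}}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\cA}{\mathcal A}
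\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\title[No degree-invariant solution to Post's problem]{There Is No Degree-Invariant Solution to Post's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03D28; Secondary 03D25, 03D32, 03E15}
\keywords{Turing degrees, pseudojump operators, Post's problem, Martin's conjecture, neutral measures, Bernoulli shifts}

\begin{document}

\begin{abstract}
Sacks asked in 1966 whether there is an index $e$ such that
$X\ltT W_e^X\ltT X'$ for every real $X$, with the degree of $W_e^X$
depending only on the degree of $X$. We show that there is none. Every
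degree-invariant pseudojump operator is equivalent on a cone to the
identity or to the Turing jump. Neither uniformity nor preservation of
order is assumed.

More generally, let $F$ be a degree-invariant Borel function strictly
above the identity. Then, on a cone, $F(X)$ computes a real which is
Martin-L\"of random relative to $X$. If in addition $F(X)$ is finitely
REA in $X$, or has PA degree relative to $X$, then $F(X)$ computes $X'$
on a cone. Under determinacy the Borel hypothesis can be dropped.
\end{abstract}
\maketitle

\section{Introduction and statements}

The pseudojump operators of Jockusch and Shore \cite{JSh,JShII} are the maps
\[
  J_e(X)=X\join W_e^X,
\]
where $W_e^X$ is the $e$th set computably enumerable (c.e.) in $X$. They
share with the Turing jump its inversion theorem, and their theory is
closely tied to the Posner--Robinson Join Theorem \cite{PR}. Jananthan
and Simpson \cite{JS} and Cintioli \cite{C} have studied how much of this
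survives inside a special $\Pi^0_1$ class. Both papers separate
pseudojumps from the jump by means of an operator satisfying
\begin{equation}\label{eq:post}
  X\ltT J_e(X)\ltT X'\qquad\text{for every }X.
\end{equation}
Such operators come from relativising a solution to Post's problem.

The jump has a further property: it is well defined on degrees. Sacks
\cite{Sacks} asked whether an operator satisfying \eqref{eq:post} can be
well defined on degrees too. This is the standard precise form of the
question whether Post's problem has a natural solution. It led to
Martin's conjecture, according to which the definable functions on the
degrees are, on a cone, just the constants, the identity, and the
iterates of the jump; see \cite{MSS}.

Negative answers have been known under extra hypotheses. Lachlan
\cite{Lachlan} excluded \emph{uniformly} invariant operators, those for
which indices witnessing $J_e(X)\eqT J_e(Y)$ depend only on indices
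witnessing $X\eqT Y$. Steel \cite{Steel} and Slaman and Steel \cite{SS}
then proved Martin's conjecture for all uniformly invariant functions.
The Join Theorem excludes \emph{order-preserving} operators: it gives an
$X$ with $X'\leT X\join J_e(\varnothing)$, and preservation of order
would make $J_e(X)$ compute this join. For order-preserving functions
in general, see Slaman and Steel \cite{SS}, Lutz and Siskind \cite{LS},
and Yu \cite{Yu}. Without either hypothesis, the closest earlier result
is due to Downey and Shore \cite{DS}. They showed that an invariant
solution would have to be low$_2$ on a cone or high$_2$ on a cone, which
leaves both possibilities open. We answer the question in full.

Reals are elements of $\Cantor$, and $(\Phi_e)_{e\in\N}$ lists the oracle
machines. Binary strings are identified with natural numbers by a
computable bijection. We write $\preceq$ for the prefix relation and
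$[\sigma]$ for the class of reals extending $\sigma$. The \emph{cone
above $B$} is $\{X:X\geT B\}$. A function $g\colon\N\to\N$ is
\emph{diagonally noncomputable} (DNC) \emph{relative to $X$} if
$g(e)\ne\Phi_e^X(e)$ whenever the latter converges. A real has \emph{PA
degree relative to $X$} if it computes such a function with values in
$\{0,1\}$. By \emph{$X$-random} we mean Martin-L\"of random relative to
$X$. Our reference for these notions is \cite{DH}.

\begin{definition}
A function $F\colon\Cantor\to\Cantor$ is \emph{degree invariant} on a
cone if $F(X)\eqT F(Y)$ whenever $X\eqT Y$ belong to that cone.
\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $J_e$ is degree invariant on a cone. Then either
$J_e(X)\eqT X$ for all $X$ in a cone, or $J_e(X)\eqT X'$ for all $X$ in
a cone. In particular, there is no $e$ such that, for all $X$ and $Y$,
\[
  X\ltT W_e^X\ltT X'
  \qquad\text{and}\qquad
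  X\eqT Y\ \Longrightarrow\ W_e^X\eqT W_e^Y.
\]
\end{theorem}

Enumerability enters only in the last step of the proof, through
Arslanov's completeness criterion. The rest applies to functions of any
Borel complexity and shows that there is a gap above the identity.

\begin{theorem}[Gap theorem]\label{thm:gap}
Let $F$ be a Borel function which, on some cone, is degree invariant and
satisfies $X\ltT F(X)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item On a cone, $F(X)$ computes an $X$-random real.
\item If $F(X)$ has PA degree relative to $X$ on a cone, then
      $X'\leT F(X)$ on a cone.
\end{enumerate}
In $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$ the same holds without the
assumption that $F$ is Borel.
\end{theorem}

It follows that the jump is the least invariant operator strictly above
the identity in the whole finite REA hierarchy. It also follows that
neither minimal covers nor relatively low PA degrees can be chosen in a
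degree-invariant Borel way (Corollary~\ref{cor:consequences}).

The reals that witness these theorems are drawn at random, from a measure
which does not depend on the operator.

\begin{theorem}[Measure dichotomy]\label{thm:measure}
For every real $B$ there is a Borel probability measure $\mu$,
concentrated on the cone above $B$, with the following property. Let $F$
be a Borel function which, on that cone, is degree invariant and
satisfies $X\leT F(X)$. Then either $F(X)\eqT X$ for $\mu$-almost every
$X$, or $F(X)$ computes an $X$-random real for $\mu$-almost every $X$.
\end{theorem}

A $\mu$-typical real $X$ contains infinitely many independent samples
from a measure $\rho$, indexed by a free group. A fixed-point theorem
lets us choose $\rho$ so that it dominates the distribution of the output
of every halting computation from $X$. Next, degree invariance gives
reductions between $F(X)$ and the values of $F$ at the shifts of $X$.
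These can be made uniform off a small exceptional class, and the spectral
gap of the shift allows the errors to be corrected by repeated majority
votes. This takes the place of Lachlan's hypothesis. Finally we compare
the distribution of $F(X)$ with $\rho$. If the two are not mutually
singular, then $F(X)\eqT X$. If they are, then $F(X)$ computes a DNC
function relative to $X$.

Several ingredients have precedents. The measure $\rho$ is a variant of
Levin's neutral measure \cite{Levin}, whose degree theory was developed
by Miller \cite{Miller} and by Day and Miller \cite{DM}. Day and Reimann
\cite{DR} used neutral measures to show that, for $A$ c.e.\ and $P$ of PA
degree, either $A\leT P$ or $0'\leT A\join P$. Their theorem is the model
for our dichotomy, with a fixed c.e.\ set in place of an operator. The
spectral gap is Kesten's \cite{Kesten}, and it is the usual source of
strong ergodicity for Bernoulli shifts. Error correction by repeated
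majorities goes back to von Neumann \cite{vN}. The link between DNC
functions and unpredictable initial segments is due to Kjos-Hanssen,
Merkle, and Stephan \cite{KMS}.

Sections~\ref{sec:shifts} and~\ref{sec:measure} set up the shift and the
measure, and Section~\ref{sec:decoding} contains the error correction.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:dichotomy},
Theorem~\ref{thm:measure} in Section~\ref{sec:random}, and
Theorem~\ref{thm:gap} in Section~\ref{sec:cones}.

\section{Shifts, expansion, and cores}\label{sec:shifts}

Unless otherwise stated, a \emph{measure} is a Borel probability measure
on $\Cantor$. The fair-coin measure is $\lambda$. A real \emph{computes}
a measure $\xi$ if it computes, from $\sigma$ and $n$, a rational within
$2^{-n}$ of $\xi[\sigma]$.

A \emph{table} is a function on $\Cantor$, with numbers or strings as
values, which depends on a fixed finite set of bits. A table is thus a
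finite object. Borel classes can be approximated in measure by clopen
classes, so every Borel function $\Cantor\to\N$ agrees with a table
outside a class of arbitrarily small measure. In particular, suppose that
$\cA_0,\cA_1,\ldots$ are Borel and $\xi(\bigcup_i\cA_i)>c$. Then there is
a table $i(\cdot)$ with
\begin{equation}\label{eq:patch}
  \xi\{X:X\in\cA_{i(X)}\}>c.
\end{equation}
We call this \emph{patching}. In applications, $\cA_i$ is the class of
$X$ for which the $i$th program performs some task, with an oracle that
includes $X$. By \eqref{eq:patch}, one program performs the task with
probability greater than $c$.

Let $\Gamma$ be the free group on $d=2^{13}$ generators, and let $S$
consist of the generators and their inverses. By a computable bijection
between $\N$ and $\Gamma\times\N$, regard a real $X$ as a family
$(X_\gamma)_{\gamma\in\Gamma}$ of reals, its \emph{columns}. The group
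acts by $(\beta X)_\gamma=X_{\beta^{-1}\gamma}$. Each $\beta\in\Gamma$
permutes the bits computably, so $\beta X\eqT X$. The \emph{neighbours}
of $X$ are the reals $sX$ with $s\in S$. Proportions of neighbours always
mean proportions of indices $s\in S$.

In this section $\mu=\nu^\Gamma$, that is, the columns are independent
with a common distribution $\nu$. This measure is $\Gamma$-invariant. Put
\[
  Ph(X)=\frac1{|S|}\sum_{s\in S}h(sX).
\]

\begin{lemma}[Expansion]\label{lem:expansion}
The action of $\Gamma$ is ergodic, and for every Borel class $\cE$,
\[
  \mu\{X:P1_{\cE}(X)\geq\mu(\cE)+\tfrac1{30}\}\leq\tfrac14\mu(\cE).
\]
\end{lemma}

\begin{proof}
Take an orthonormal basis of $L^2(\nu)$ containing the constant $1$.
Consider the products of nonconstant basis functions evaluated at
finitely many distinct columns, with at least one factor. They form an
orthonormal basis of the space of mean-zero functions in $L^2(\mu)$. An
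element of $\Gamma$ fixing such a product preserves a nonempty finite
subset of $\Gamma$, so it has finite order and is trivial. Thus $\Gamma$
permutes this basis freely.

On mean-zero functions, $P$ is therefore a direct sum of copies of the
simple random walk operator on $\ell^2(\Gamma)$. By Kesten
\cite{Kesten}, that operator has norm $\sqrt{2d-1}/d<1/64$. Hence every
invariant function in $L^2(\mu)$ is constant, and
\[
  \|P1_{\cE}-\mu(\cE)\|_2^2\leq64^{-2}\mu(\cE).
\]
Chebyshev's inequality finishes the proof, since $(30/64)^2<1/4$.
\end{proof}

Our reductions will fail on a small class. The next lemma, a version of
the familiar pruning argument for expander graphs, enlarges that class
slightly so that its effect on the remaining points does not accumulate.

\begin{lemma}[Cores]\label{lem:core}
Let $0<\eta\leq1/60$, and let $\cG$ be Borel with $\mu(\cG)\geq1-\eta$.
There is a Borel class $\cC\subseteq\cG$, with $\mu(\cC)\geq1-2\eta$,
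having the following property. Suppose that $\cE$ and $\cE'\subseteq\cC$
are Borel, and that for every $X\in\cE'$ a proportion at least
$\mu(\cE)+0.1$ of the neighbours of $X$ lie in $\cE$ or outside $\cC$.
Then $\mu(\cE')\leq\mu(\cE)/4$.
\end{lemma}

\begin{proof}
Define an increasing sequence of Borel classes by
\[
  \cB_0=\Cantor\setminus\cG,\qquad
  \cB_{k+1}=\cB_0\cup\{X:P1_{\cB_k}(X)\geq\tfrac1{15}\}.
\]
If $\mu(\cB_k)\leq2\eta\leq1/30$, then Lemma~\ref{lem:expansion} gives
$\mu(\cB_{k+1})\leq\eta+\eta/2$. So $\mu(\cB_k)\leq2\eta$ for all $k$.
Let $\cC$ be the complement of $\bigcup_k\cB_k$.

Let $X\in\cC$. Since $S$ is finite, the neighbours of $X$ outside $\cC$
all lie in a single $\cB_k$. Their proportion is less than $1/15$,
because $X\notin\cB_{k+1}$. Every $X\in\cE'$ therefore satisfies
$P1_{\cE}(X)\geq\mu(\cE)+1/30$, and Lemma~\ref{lem:expansion} applies.
\end{proof}

\section{The construction of the measure}\label{sec:measure}

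For a measure $\rho$, let $\mu_\rho$ be the distribution of the real $X$
with columns
\[
  X_\gamma=U_\gamma\join V_\gamma,
\]
where the $U_\gamma$ have distribution $\rho$, the $V_\gamma$ have
distribution $\lambda$, and all are independent.
Section~\ref{sec:shifts} applies to $\mu_\rho$. The $V_\gamma$ will be
needed only in Section~\ref{sec:random}.

The $\mu_\rho$-measure of a clopen class is an effectively given
polynomial in finitely many values $\rho[\sigma]$. Hence
$\rho\mapsto\mu_\rho$ is continuous in the weak$^*$ topology, and every
real computing $\rho$ computes $\mu_\rho$.

When $\Phi_e^X(e)$ converges, write $d_e(X)$ for its value, read as a
binary string.

\begin{lemma}[The fixed point]\label{lem:neutral}
For every real $B$ there is a measure $\rho$ such that
$\rho(\{B\})\geq1/2$ and, for all $e$ and $\sigma$,
\begin{equation}\label{eq:neutral}
  \mu_\rho\{X:d_e(X)\text{ converges and extends }\sigma\}
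  \leq2^{e+2}\rho[\sigma].
\end{equation}
\end{lemma}

\begin{proof}
Let $d_{e,t}(X)=d_e(X)\concat0^\omega$ if $\Phi_e^X(e)$ halts within $t$
steps, and let $d_{e,t}(X)=0^\omega$ otherwise. This is a continuous map
on $\Cantor$. With $\delta_B$ the point mass at $B$, put
\[
  T_t(\rho)=\tfrac12\delta_B+\sum_{e\in\N}2^{-e-2}(d_{e,t})_*\mu_\rho,
\]
where $(d_{e,t})_*$ denotes the image measure. Then $T_t$ is a continuous
map of the compact convex set of measures into itself. By the
Schauder--Tychonoff theorem it has a fixed point $\rho_t$. Let $\rho$ be
the limit of a convergent subsequence of $(\rho_t)$.

For all $t$ and $n$ we have $\rho_t[B\res n]\geq1/2$, and so
$\rho(\{B\})\geq1/2$. Fix $e$ and $\sigma$. Let $\cH_u$ be the clopen
class of those $X$ for which $d_e(X)$ converges within $u$ steps and
extends $\sigma$. For $t\geq u$ the fixed-point equation gives
\[
  \mu_{\rho_t}(\cH_u)\leq2^{e+2}\rho_t[\sigma].
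\]
By continuity the same inequality holds for $\rho$. Letting $u$ tend to
infinity proves \eqref{eq:neutral}.
\end{proof}

From here to the end of Section~\ref{sec:random}, fix $B$, a measure
$\rho$ as in Lemma~\ref{lem:neutral}, and $\mu=\mu_\rho$. The phrase
``almost every'' refers to $\mu$ when no other measure is named.

\begin{lemma}\label{lem:learn}
Almost every $X$ computes both $B$ and $\rho$.
\end{lemma}

\begin{proof}
Almost surely some $U_\gamma$ equals $B$. For the second assertion, list
all pairs $(\sigma,n)$ effectively as $(\sigma_j,n_j)$, and list $\Gamma$
effectively without repetitions. Estimate $\rho[\sigma_j]$ by the
frequency of extensions of $\sigma_j$ among the first $2^j4^{n_j}$ of the
$U_\gamma$. By Chebyshev's inequality, the error exceeds $2^{-n_j}$ with
probability at most $2^{-j}$. By the Borel--Cantelli lemma, almost surely
only finitely many estimates need correction.
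\end{proof}

\section{Sketches and decoding}\label{sec:decoding}

\begin{definition}
A function $F$ is \emph{admissible} if it has the form
$F(X)=X\join f(X)$ with $f$ Borel, and $F(\gamma X)\eqT F(X)$ for every
$\gamma\in\Gamma$ and almost every $X$.
\end{definition}

Fix an admissible $F$, and let $\kappa=F_*\mu$ be the distribution of
$F(X)$. We show that a single value of $F$ yields a rough description of
$\kappa$, and that such a description suffices to compute $F(X)$ from $X$.

\begin{definition}
A \emph{sketch} of a measure $\xi$ is a set of clopen classes which
contains every clopen $\cD$ with $\xi(\cD)\geq0.9$ and no $\cD$ with
$\xi(\cD)\leq0.7$. A real \emph{enumerates a sketch} of $\xi$ if some
sketch of $\xi$ is c.e.\ in it.
\end{definition}

Given $0<\eta\leq1/60$, patching provides Turing functionals
$(\Psi_s)_{s\in S}$ and a Borel class $\cG$ with $\mu(\cG)\geq1-\eta$
such that $\Psi_s(F(X))=F(sX)$ for all $X\in\cG$ and $s\in S$. Here we
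use that $X$ can be read from $F(X)$. Let $\cC\subseteq\cG$ be given by
Lemma~\ref{lem:core}, so that
\begin{equation}\label{eq:edges}
  \Psi_s(F(X))=F(sX)\qquad(X\in\cC,\ s\in S).
\end{equation}
As usual, we regard $\Psi_s$ as a total computable map on strings,
monotone under $\preceq$, with $\Psi_s(Z)=\bigcup_n\Psi_s(Z\res n)$.
Since $\eta$ is arbitrary, it is enough to prove the next two
propositions for almost every $X\in\cC$.

\subsection{From a value to a sketch}

\begin{proposition}\label{prop:sketch}
For almost every $X$, the real $F(X)$ enumerates a sketch of $\kappa$.
\end{proposition}

\begin{proof}
\noindent\emph{The vote.}
For a clopen class $\cD$, define sets of strings by
\begin{align*}
  A_0&=\{\sigma:[\sigma]\subseteq\cD\},\\
  A_{k+1}&=\{\sigma:\Psi_s(\sigma)\in A_k
             \text{ for at least $0.8|S|$ elements }s\in S\}.
\end{align*}
These sets are closed under extension and are computable uniformly in
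$\cD$ and $k$. Say that $X$ \emph{accepts $\cD$ at depth $k$} if $F(X)$
has a prefix in $A_k$. Acceptance at depth $0$ means $F(X)\in\cD$. By
\eqref{eq:edges}, a member of $\cC$ accepts at depth $k+1$ exactly when a
proportion at least $0.8$ of its neighbours accept at depth $k$.

\smallskip
\noindent\emph{Probability of a wrong outcome.}
Suppose that $\kappa(\cD)\leq0.7$. Let $\cE_k$ consist of the members of
$\cC$ which accept at depth $k$. Then $\mu(\cE_0)\leq0.7$. Each member of
$\cE_{k+1}$ has a proportion at least $0.8$ of its neighbours in $\cE_k$
or outside $\cC$. By Lemma~\ref{lem:core} and induction,
$\mu(\cE_k)\leq0.7\cdot4^{-k}$.

Suppose instead that $\kappa(\cD)\geq0.9$. Let $\cE_k$ now consist of the
members of $\cC$ which do not accept at depth $k$. Then
$\mu(\cE_0)\leq0.1$. Each member of $\cE_{k+1}$ has a proportion greater
than $0.2$ of its neighbours in $\cE_k$ or outside $\cC$. In the same
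way, $\mu(\cE_k)\leq0.1\cdot4^{-k}$.

\smallskip
\noindent\emph{The sketch.}
List the clopen classes effectively and without repetitions as
$\cD_0,\cD_1,\ldots$. The set
\[
  \{\cD_k:X\text{ accepts }\cD_k\text{ at depth }k\}
\]
is c.e.\ in $F(X)$. By the Borel--Cantelli lemma, for almost every
$X\in\cC$ it differs only finitely from a sketch of $\kappa$.
\end{proof}

\subsection{From a sketch to almost all values}

\begin{proposition}\label{prop:decode}
Suppose that $Z$ computes $\rho$ and enumerates a sketch of $\kappa$.
Then $F(X)\leT X\join Z$ for almost every $X$.
\end{proposition}

\begin{proof}
\noindent\emph{Initial guesses.}
Let $p$ be a table whose values are strings of length $N$. The class
$\{X\join Y:p(X)\preceq X\join Y\}$ is clopen, and its $\kappa$-measure
is $\mu\{X:p(X)=F(X)\res N\}$. For some $p$ this is at least $0.9$. By
searching its sketch, $Z$ therefore finds, uniformly in $N$, a table
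$p_N$ with
\begin{equation}\label{eq:guess}
  \mu\{X:p_N(X)\ne F(X)\res N\}<0.3.
\end{equation}

\smallskip
\noindent\emph{Corrected guesses.}
Put $r_{N,0}=p_N$. Let $r_{N,k+1}(X)$ be the longest string which is a
prefix of
\begin{equation}\label{eq:vote}
  \Psi_{s^{-1}}\bigl(r_{N,k}(sX)\bigr)
\end{equation}
for more than half of the $s\in S$. The empty string has this property,
and any two strings with this property are comparable, so the definition
makes sense. Each $r_{N,k}$ is a table, and $Z$ computes it uniformly in
$N$ and $k$.

\smallskip
\noindent\emph{The corrected guesses are rarely wrong.}
Let $\cE_{N,k}=\{X\in\cC:r_{N,k}(X)\npreceq F(X)\}$. If
$sX\in\cC\setminus\cE_{N,k}$, then \eqref{eq:edges}, applied at $sX$,
shows that the string \eqref{eq:vote} is a prefix of $F(X)$. Hence each
member of $\cE_{N,k+1}$ has more than half of its neighbours in
$\cE_{N,k}$ or outside $\cC$. By \eqref{eq:guess},
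Lemma~\ref{lem:core}, and induction,
\begin{equation}\label{eq:sound}
  \mu(\cE_{N,k})\leq0.3\cdot4^{-k}\qquad\text{for all }N,k.
\end{equation}

\smallskip
\noindent\emph{Some corrected guess is usually long.}
Let $\cM_{N,k,n}=\{X\in\cC:F(X)\res n\npreceq r_{N,k}(X)\}$. We show by
induction on $k$ that
\begin{equation}\label{eq:complete}
  \inf_N\mu(\cM_{N,k,n})\leq0.3\cdot4^{-k}\qquad\text{for all }n.
\end{equation}
For $k=0$, take $N=n$. Assume \eqref{eq:complete} for $k$, and fix $n$
and $0<\varepsilon<0.05$. By \eqref{eq:edges}, for large enough $\ell$
the class
\[
  \cH=\{X\in\cC:|\Psi_s(F(X)\res\ell)|<n\text{ for some }s\in S\}
\]
has measure less than $\varepsilon$. By the induction hypothesis at
length $\ell$, we can choose $N$ so that $\cE=\cH\cup\cM_{N,k,\ell}$
satisfies
\[
  \mu(\cE)\leq0.3\cdot4^{-k}+2\varepsilon\leq0.4.
\]
If $sX\in\cC\setminus\cE$, then
\[
  F(X)\res n\preceq\Psi_{s^{-1}}\bigl(F(sX)\res\ell\bigr)
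            \preceq\Psi_{s^{-1}}\bigl(r_{N,k}(sX)\bigr).
\]
Hence each member of $\cM_{N,k+1,n}$ has at least half of its neighbours
in $\cE$ or outside $\cC$. Lemma~\ref{lem:core} gives
$\mu(\cM_{N,k+1,n})\leq\mu(\cE)/4$. As $\varepsilon$ is arbitrary, this
completes the induction.

\smallskip
\noindent\emph{The reduction.}
We may not be able to recognise a suitable $N$ in \eqref{eq:complete}, so
we try a bounded number of candidates. Fix $n$, and consider the clopen
classes $\cL_N=\{X:|r_{N,n}(X)|\geq n\}$. Using $Z$, enumerate a list
$N_1,N_2,\ldots$ as follows. Given $N_1,\ldots,N_j$, where $j\geq0$,
search for an $N$ with
\[
  \mu\bigl(\cL_N\setminus(\cL_{N_1}\cup\dots\cup\cL_{N_j})\bigr)>2^{-n},
\]
and append the first one found. This condition is c.e.\ in $Z$, since $Z$
computes $\mu$. The list has at most $2^n$ entries. If $\cL$ is the union
of the listed classes, then $\mu(\cL_N\setminus\cL)\leq2^{-n}$ for every
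$N$. Since $\cC\setminus\cL_N\subseteq\cM_{N,n,n}$, it follows from
\eqref{eq:complete} that $\mu(\cC\setminus\cL)\leq2^{-n}+4^{-n}$.

With oracle $X\join Z$ and input $n$, wait for the first listed $N_i$
with $X\in\cL_{N_i}$, and output $r_{N_i,n}(X)\res n$. For $X\in\cC$ the
output is $F(X)\res n$, unless $X\notin\cL$ or $X$ lies in one of the
classes $\cE_{N_i,n}$. By \eqref{eq:sound}, these exceptions have measure
at most
\[
  2^{-n}+4^{-n}+2^n4^{-n}\leq3\cdot2^{-n}.
\]
So for almost every $X\in\cC$ the output is $F(X)\res n$ for all large
$n$, and $F(X)\leT X\join Z$.
\end{proof}

By Lemma~\ref{lem:learn} and Proposition~\ref{prop:sketch}, the
hypothesis of Proposition~\ref{prop:decode} holds for $\kappa$-almost
every $Z$. Consequently
\begin{equation}\label{eq:exchange}
  F(X)\leT X\join Z\qquad\text{for $(\mu\times\kappa)$-almost every }(X,Z).
\end{equation}
Here and below, the relations to which we apply Fubini's theorem are
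Borel, because $F$ is Borel and there are only countably many programs.

\subsection{Removing a random oracle}

A sketch is enough to run the classical majority argument of de Leeuw,
Moore, Shannon, and Shapiro and of Sacks; see \cite{DH}.

\begin{lemma}\label{lem:majority}
Suppose that $A$ enumerates a sketch of a measure $\xi$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $Y$ is a real and $\xi\{Z:Y\leT A\join Z\}>0.9$, then $Y\leT A$.
\item Let $h\colon\N\to\N$. If $A\join Z$ computes a pointwise upper
      bound for $h$ for a class of $Z$ of $\xi$-measure greater than
      $0.9$, then $A$ computes such a bound.
\end{enumerate}
\end{lemma}

\begin{proof}
By patching, a single functional $\Theta^{A\join Z}$ performs the task
for all $Z$ in a class $\cW$ with $\xi(\cW)>0.9$. Given $n$, use $A$ to
search for a number $t$ and a class $\cD$ in the sketch such that
$\Theta^{A\join Z}(n)$ halts within $t$ steps for every $Z\in\cD$. In
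case (i), require also that its value be constant on $\cD$. Output the
largest value taken on $\cD$.

The search ends. Indeed, consider the clopen class of $Z$ for which the
computation halts within $t$ steps, with value $Y(n)$ in case (i). For
large $t$ it has measure at least $0.9$, so it belongs to the sketch. The
output is correct because every class in the sketch has measure greater
than $0.7$ and therefore meets $\cW$.
\end{proof}

\section{The dichotomy and Sacks's question}\label{sec:dichotomy}

We keep the admissible function $F$ and compare $\kappa$ with $\rho$.

\begin{proposition}\label{prop:nonsingular}
If $\kappa$ and $\rho$ are not mutually singular, then $F(X)\eqT X$ for
almost every $X$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:learn} and \eqref{eq:exchange}, almost every $X$
computes $\rho$ and is such that the Borel class
$\cW=\{Z:F(X)\leT X\join Z\}$ has $\kappa$-measure $1$. Fix such an $X$.
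The hypothesis implies $\rho(\cW)>0$, so there is a string $\sigma$ with
$\rho(\cW\cap[\sigma])>0.9\,\rho[\sigma]$. Let $\xi$ be $\rho$
conditioned on $[\sigma]$. Then $X$ computes $\xi$ and hence enumerates
the sketch $\{\cD:\xi(\cD)>0.8\}$. By Lemma~\ref{lem:majority}(i),
$F(X)\leT X$.
\end{proof}

\begin{proposition}\label{prop:singular}
If $\kappa$ and $\rho$ are mutually singular, then for almost every $X$
the real $F(X)$ computes a DNC function relative to $X$.
\end{proposition}

\begin{proof}
Define
\[
  h_X(e)=
  \begin{cases}
    |d_e(X)|+1,&\text{if $d_e(X)$ converges and }d_e(X)\preceq F(X),\\
    0,&\text{otherwise}.
  \end{cases}
\]
If $g\geq h_X$ pointwise, then $e\mapsto F(X)\res g(e)$ is DNC relative
to $X$. It therefore suffices to compute an upper bound for $h_X$ from
$F(X)$. We first do so with an auxiliary oracle, which we then remove.

\smallskip
\noindent\emph{A test relative to $Z$.}
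Fix a real $Z$ which computes $\rho$ and satisfies $F(X)\leT X\join Z$
for almost every $X$. This holds for $\kappa$-almost every $Z$. Put
\[
  m_i(\sigma)=\mu\{X:\Phi_i^{X\join Z}(k){\downarrow}=\sigma(k)
                     \text{ for all }k<|\sigma|\},
  \qquad
  m(\sigma)=\sum_i2^{-i-1}m_i(\sigma).
\]
The oracle $Z$ approximates $m(\sigma)$ from below, uniformly in
$\sigma$, and the sum of $m$ over any prefix-free set is at most $1$. The
sets
\[
  \Omega_e=\{\sigma:\rho[\sigma]<2^{-2e-2}m(\sigma)\}
\]
are thus uniformly c.e.\ in $Z$.

\smallskip
\noindent\emph{Almost surely $F(X)$ has a prefix in every $\Omega_e$.}
Fix $e$, and let $\cT$ be the closed class of reals with no prefix in
$\Omega_e$. Let $\cG_i=\{X:\Phi_i^{X\join Z}=F(X)\}$, and let $\kappa_i$
be the finite measure given by
$\kappa_i(\cA)=\mu(\cG_i\cap F^{-1}(\cA))$. Then
$\kappa_i[\sigma]\leq m_i(\sigma)\leq2^{i+1}m(\sigma)$. If $[\sigma]$
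meets $\cT$, then $\sigma\notin\Omega_e$. Hence, for every $\sigma$,
\[
  \kappa_i(\cT\cap[\sigma])\leq2^{i+2e+3}\rho[\sigma].
\]
This inequality passes from cylinders to open classes, and by regularity
to Borel classes. So the restriction of $\kappa_i$ to $\cT$ is absolutely
continuous with respect to $\rho$. It is also singular to $\rho$, since
$\kappa_i\leq\kappa$. Thus $\kappa_i(\cT)=0$. The classes $\cG_i$ cover
almost every real, and therefore $\kappa(\cT)=0$.

\smallskip
\noindent\emph{The string $d_e(X)$ rarely has a prefix in $\Omega_e$.}
Sum \eqref{eq:neutral} over the $\preceq$-minimal members $\sigma$ of
$\Omega_e$. This gives
\[
  \mu\{X:d_e(X)\text{ converges and has a prefix in }\Omega_e\}
  \leq\sum_\sigma2^{e+2}\rho[\sigma]
  \leq2^{-e}\sum_\sigma m(\sigma)\leq2^{-e}.
\]
Almost every $X$ thus belongs to only finitely many of these classes.

\smallskip
\noindent\emph{The bound.}
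Take $X$ satisfying the conclusions of the last two steps. Given $e$, use
$F(X)\join Z$ to find $\sigma_e\in\Omega_e$ with $\sigma_e\preceq F(X)$.
For all but finitely many $e$, the string $d_e(X)$, if it exists, does
not extend $\sigma_e$. If it is a prefix of $F(X)$, it is then shorter
than $\sigma_e$. So $h_X(e)\leq|\sigma_e|$ for all but finitely many $e$,
and $F(X)\join Z$ computes an upper bound for $h_X$.

\smallskip
\noindent\emph{Removal of $Z$.}
By Fubini's theorem, for almost every $X$ the last conclusion holds for
$\kappa$-almost every $Z$. The function $h_X$ does not depend on $Z$. By
Proposition~\ref{prop:sketch}, for almost every $X$ we may apply
Lemma~\ref{lem:majority}(ii) with $A=F(X)$ and $\xi=\kappa$. It shows
that $F(X)$ computes an upper bound for $h_X$.
\end{proof}

We use two classical theorems. The first is the relativised form of
\emph{Arslanov's completeness criterion} \cite{Arslanov}, stated for DNC
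functions as in \cite{JLSS}: if $J_e(X)$ computes a DNC function relative
to $X$, then $J_e(X)\eqT X'$. The second is \emph{Martin's cone theorem}
\cite{Martin68,Martin75}: a Borel class closed under $\eqT$ either
contains a cone or is disjoint from a cone. Under $\mathsf{AD}$ this
holds for every class closed under $\eqT$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J_e$ be degree invariant on the cone above $B_0$. Take any
$B\geT B_0$, and form $\mu$ from $B$. Almost every $X$ computes $B$, by
Lemma~\ref{lem:learn}, and $\gamma X\eqT X$ for all $\gamma\in\Gamma$.
Hence $J_e$ is admissible. By Propositions~\ref{prop:nonsingular}
and~\ref{prop:singular} and Arslanov's criterion, there is an $X\geT B$
with
\begin{equation}\label{eq:witness}
  J_e(X)\eqT X\qquad\text{or}\qquad J_e(X)\eqT X'.
\end{equation}

The classes $\{X\geT B_0:J_e(X)\eqT X\}$ and
$\{X\geT B_0:J_e(X)\eqT X'\}$ are Borel and closed under $\eqT$. We have
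shown that their union meets every cone. They cannot both be disjoint
from cones, so one of them contains a cone. For the last assertion of the
theorem, note that $X\leT W_e^X$ implies $J_e(X)\eqT W_e^X$.
\end{proof}

\begin{remark}\label{rem:weak}
The negative answer to Sacks's question is already contained in
\eqref{eq:witness}, and so uses no determinacy. It also uses invariance
only under $\Gamma$. Thus every operator satisfying \eqref{eq:post} takes
Turing inequivalent values at two reals which differ by a computable
permutation of $\N$. The permutation can be taken from a fixed finite
list, namely $S$.
\end{remark}

\section{Random reals and PA degrees}\label{sec:random}

We now use the fair-coin halves of the columns. For reals $X$ and $R$,
let $\pi(X,R)$ be obtained from $X$ by replacing $V_1$ with $V_1\join R$,
where $1$ is the identity of $\Gamma$. Then
\begin{equation}\label{eq:pi}
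  \pi(X,R)\eqT X\join R,\qquad \pi_*(\mu\times\lambda)=\mu.
\end{equation}
The next lemma shows that a DNC function can select from $R$ a sequence
of bits which is random even relative to $R$.

\begin{lemma}\label{lem:extract}
Let $g$ be DNC relative to $X$. For a class of reals $R$ of
$\lambda$-measure at least $1/2$, the oracle $g\join X\join R$ computes
an $(X\join R)$-random real.
\end{lemma}

\begin{proof}
\noindent\emph{Avoiding small c.e.\ sets.}
We recall a standard fact; see \cite{KMS}. Given $k\geq1$ and an index of
an $X$-c.e.\ set with at most $k$ elements, $g$ computes a number outside
that set. To see this, identify $\N$ with $\N^k$. For $i<k$, find $e_i$
such that $\Phi_{e_i}^X(e_i)$ is the $i$th coordinate of the $i$th
element enumerated, if there is one. Then $(g(e_0),\ldots,g(e_{k-1}))$ is
not in the set.

\smallskip
\noindent\emph{Weights.}
Regard $R$ as an array of bits $R(n,j)$. For a finite or infinite
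sequence $a$ of natural numbers, let $R_a$ be the binary sequence of the
same length with $R_a(n)=R(n,a(n))$. The universal Martin-L\"of test
provides open classes $\cU^R$, uniformly $\Sigma^0_1$ in $X\join R$, such
that $\lambda(\cU^R)\leq1/4$ and every real outside $\cU^R$ is
$(X\join R)$-random. For finite $a$, put
\[
  w(a)=\int2^{|a|}\lambda\bigl(\cU^R\cap[R_a]\bigr)\,d\lambda(R).
\]
The oracle $X$ approximates $w(a)$ from below, uniformly in $a$, and the
empty sequence has weight at most $1/4$.

Let $|a|=n$. For $c<2$ put
$u_c(R)=2^{n+1}\lambda(\cU^R\cap[R_a\concat c])\in[0,1]$. Then
\[
  w(a\concat j)=\int u_{R(n,j)}(R)\,d\lambda(R)
  =w(a)+\int(-1)^{R(n,j)}\,\frac{u_0(R)-u_1(R)}2\,d\lambda(R).
\]
The functions $R\mapsto(-1)^{R(n,j)}$, for $j\in\N$, are orthonormal.
Bessel's inequality gives
\begin{equation}\label{eq:bessel}
  \sum_j\bigl(w(a\concat j)-w(a)\bigr)^2\leq\tfrac14.
\end{equation}

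\smallskip
\noindent\emph{Selection.}
Put $\theta_n=1/2-2^{-n-2}$. If $|a|=n$ and $w(a)\leq\theta_n$, then by
\eqref{eq:bessel} the $X$-c.e.\ set $\{j:w(a\concat j)>\theta_{n+1}\}$
has at most $4^{n+2}$ elements. By the first step, $g\join X$ computes an
infinite sequence $a$ with $w(a\res n)\leq\theta_n<1/2$ for all $n$. If
$R_a\in\cU^R$, then the integrand defining $w(a\res n)$ equals $1$ at $R$
for all large $n$. By Fatou's lemma, $\lambda\{R:R_a\in\cU^R\}\leq1/2$.
For every other $R$, the real $R_a$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
The measure $\mu$ is concentrated on the cone above $B$ by
Lemma~\ref{lem:learn}. Replacing $F(X)$ by $X\join F(X)$ does not change
its degree on that cone and makes $F$ admissible. By
Proposition~\ref{prop:nonsingular}, we may assume that $\kappa$ and
$\rho$ are mutually singular.

For $(\mu\times\lambda)$-almost every $(X,R)$, the real $A=F(\pi(X,R))$
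computes $X\join R$ and enumerates a sketch of $\kappa$, by \eqref{eq:pi}
and Proposition~\ref{prop:sketch}. By \eqref{eq:exchange}, we may also
assume that $F(X)\leT A\join Z$ for $\kappa$-almost every $Z$.
Lemma~\ref{lem:majority}(i) then gives $F(X)\leT A$. So, by
Proposition~\ref{prop:singular}, for almost every $X$ there is a function
$g$, DNC relative to $X$, such that
\[
  g\join X\join R\leT F(\pi(X,R))\qquad\text{for $\lambda$-almost every }R.
\]
By Lemma~\ref{lem:extract} and \eqref{eq:pi}, the Borel class
\[
  \{Y:F(Y)\text{ computes a $Y$-random real}\}
\]
has $\mu$-measure at least $1/2$. It is $\Gamma$-invariant modulo a null
class, so it has measure $1$ by ergodicity.
\end{proof}

\begin{proposition}\label{prop:PA}
Let $F$ be admissible. If $F(X)$ has PA degree relative to $X$ for almost
every $X$, then $X'\leT F(X)$ for almost every $X$.
\end{proposition}

\begin{proof}
By \eqref{eq:exchange}, \eqref{eq:pi}, and Fubini's theorem,
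$(\mu\times\kappa)$-almost every pair $(X,Z)$ has the following property.
For $\lambda$-almost every $R$, the oracle $X\join Z\join R$ computes
$F(\pi(X,R))$, and with it a $\{0,1\}$-valued DNC function relative to
$X\join R$. Fix such a pair. By patching, a single functional
$\Theta^{X\join Z\join R}$ computes such a function for a class of $R$ of
measure greater than $0.9$.

Given $e$, compute an index $k$ such that $\Phi_k^{X\join R}(k)$ runs
$\Phi_e^X(e)$ and, if this halts after exactly $t$ steps, outputs $R(t)$.
For each $L$, let $\cD_L$ be the clopen class of $R$ for which
$\Theta^{X\join Z\join R}(k)$ halts within $L$ steps, with value in
$\{0,1\}$, and reads $R$ only below $L$. Using $X\join Z$, find $L$ with
$\lambda(\cD_L)>0.9$.

Suppose that $\Phi_e^X(e)$ halts after exactly $t\geq L$ steps. The bit
$R(t)$ is independent of $R\res L$, so the value of $\Theta$ equals
$R(t)$ on half of $\cD_L$. Then $\Theta$ fails with probability greater
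than $0.45$, a contradiction. Hence $e\in X'$ if and only if
$\Phi_e^X(e)$ halts in fewer than $L$ steps, and $X'\leT X\join Z$.

For almost every $X$ this holds for $\kappa$-almost every $Z$.
Proposition~\ref{prop:sketch} and Lemma~\ref{lem:majority}(i) now give
$X'\leT F(X)$.
\end{proof}

\section{The gap theorem and iterated pseudojumps}\label{sec:cones}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose $B_0$ so that the hypotheses hold on the cone above $B_0$,
including, for part (ii), the additional one. The classes
\[
  \{X\geT B_0:F(X)\text{ computes an $X$-random real}\},
  \qquad
  \{X\geT B_0:X'\leT F(X)\}
\]
are Borel and closed under $\eqT$. Let $B\geT B_0$, and form $\mu$ from
$B$. The first class has measure $1$ by Theorem~\ref{thm:measure}. Under
the hypothesis of (ii), the second has measure $1$ by
Proposition~\ref{prop:PA}, applied to $X\mapsto X\join F(X)$. So the
relevant class meets every cone, and by the cone theorem it contains a
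cone.

Under $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$, every function $F$ is
$\mu$-measurable and so agrees almost everywhere with a Borel function
$f$. Then $X\mapsto X\join f(X)$ is admissible. The proofs in
Sections~\ref{sec:shifts}--\ref{sec:random} use only admissibility and
need no choice beyond $\mathsf{DC}$. The argument ends as before, by the
cone theorem for arbitrary classes.
\end{proof}

Say that $A$ is \emph{finitely REA in $X$} if
$A\eqT J_{e_n}(\cdots J_{e_1}(X)\cdots)$ for some $n$ and
$e_1,\ldots,e_n$. In the following corollary, $n$ and the indices may
vary with $X$.

\begin{corollary}\label{cor:consequences}
Let $F$ be as in Theorem~\ref{thm:gap}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $F(X)$ is finitely REA in $X$ on a cone, then $X'\leT F(X)$ on a
      cone.
\item On a cone, $F(X)$ is not a minimal cover of $X$.
\item There is no cone on which $F(X)$ has PA degree relative to $X$ and
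      $F(X)'\eqT X'$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:gap}(i), on a cone $F(X)$ computes an $X$-random real
$R=R_0\join R_1$. By Ku\v cera's theorem, $R$ computes a DNC function
relative to $X$; see \cite{DH}. Jockusch, Lerman, Soare, and Solovay
\cite{JLSS} extended Arslanov's criterion to the finite REA hierarchy.
Relativised, their theorem says that a real which is finitely REA in $X$
and computes a DNC function relative to $X$ also computes $X'$. This
proves (i).

By van Lambalgen's theorem, $R_0$ is $X$-random and $R_1$ is
$(X\join R_0)$-random. Hence $X\ltT X\join R_0\ltT F(X)$, which proves
(ii). Part (iii) follows from Theorem~\ref{thm:gap}(ii), since
$X'\leT F(X)$ implies $X''\leT F(X)'$.
\end{proof}

\section{Concluding remarks and further questions}

Theorem~\ref{thm:main} is Martin's conjecture for pseudojump operators.
The conjecture predicts that every degree-invariant Borel function
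strictly above the identity computes the jump on a cone, and we have not
proved this. By Theorem~\ref{thm:gap}, Corollary~\ref{cor:consequences},
and the cone theorem, a counterexample would behave as follows on a cone:
$F(X)$ would compute an $X$-random real, while being neither finitely REA
in $X$ nor of PA degree relative to $X$. The prediction is therefore
equivalent to the assertion that Theorem~\ref{thm:gap}(i) remains true
with PA degrees in place of random reals. The case $F(X)\leT X'$ is a
natural one to consider first.

No such improvement is possible in Theorem~\ref{thm:measure}, whatever
measure $\mu$ is used. By Fubini's theorem, for $\lambda$-almost every
$R$ the degree-invariant function $F(X)=X\join R$ is, for $\mu$-almost
every $X$, strictly above $X$ and not above $X'$. A proof of the full
prediction along these lines would need a measure depending on $F$, or
several measures at once.

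One may also ask Sacks's question one level higher. Is there a
degree-invariant operator $F$, with $F(X)$ c.e.\ in $X'$, such that
$X'\ltT F(X)\ltT X''$ on a cone? By Arslanov's criterion, a negative
answer would follow from a version of Theorem~\ref{thm:gap}(i) with the
jump in place of the identity. Lemma~\ref{lem:neutral} relies on the
openness of the event that a computation from $X$ halts, and this fails
for computations from $X'$.

\end{document}
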